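\documentclass[12pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{S.\arabic{lemma}}
\numberwithin{equation}{section}

\def\Rb{\mathbb{R}}
\def\Hcal{\mathcal{H}}
\def\Acal{\mathcal{A}}
\def\Fcal{\mathcal{F}}
\def\fa{\mathfrak{a}}
\def\Ai{\operatorname{Ai}}
\def\cov{\operatorname{cov}}
\def\Var{\operatorname{Var}}
\def\Real{\operatorname{Re}}

\begin{document}

\title{The Exact Order of the Pickands Constant\\ for Rough Gaussian Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Pickands constant $\Hcal_\alpha$ governs the tail of the maximum of a Gaussian process whose correlation behaves like $1-|t|^\alpha$ near the origin. Its size as $\alpha\to0$ is an open problem: the known upper and lower bounds differ by a factor exponential in $1/\alpha$. We determine it up to a constant factor,
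\[
\Hcal_\alpha\asymp \alpha^{-2/3}\,(e^3\alpha/2)^{1/\alpha}\exp\{-\fa\,(2/\alpha)^{1/3}\},
\]
where $-\fa=-2.338\ldots$ is the largest zero of the Airy function, and we prove the corresponding formula in every dimension. The formula follows from two-sided bounds on the excursion probability that hold from the typical size of the maximum upwards. The same bounds show that the expected supremum on $[0,1]$ of fractional Brownian motion with Hurst index $H\to0$ is $(2/H)^{1/2}-2^{-1/2}\fa H^{1/6}+O(H^{1/2})$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Scanning a spatial domain for a signal, building a simultaneous confidence band, and bounding the overflow probability of a queue all require the tail of the maximum of a Gaussian field. For fields that are not smooth, the basic result is due to \citet{Pickands1969}, with extensions to $\Rb^d$ by \citet{Qualls1973} and \citet[Theorem~7.1]{Piterbarg1996}. Let $Z$ be a centered, continuous, stationary Gaussian field on $\Rb^d$ whose covariance satisfies $r(t)<1$ for $t\neq0$ and $r(t)=1-|\lambda t|^\alpha+o(|t|^\alpha)$ as $t\to0$, where $0<\alpha\le2$ and $\lambda>0$. Then, as $x\to\infty$,
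\begin{equation}\label{eq:pickands}
P\Big\{\sup_{t\in[0,1]^d}Z(t)\ge x\Big\}\sim \frac{\lambda^d\,\Hcal_{\alpha,d}}{\sqrt{2\pi}}\;x^{2d/\alpha-1}e^{-x^2/2}.
\end{equation}
The \textit{Pickands constant} in this formula is
\[
\Hcal_{\alpha,d}=\lim_{T\to\infty}T^{-d}\,E\exp\Big[\sup_{t\in[0,T]^d}\{X(t)-|t|^\alpha\}\Big],
\]
where $X$ is the centered Gaussian field with $X(0)=0$ and $\Var\{X(s)-X(t)\}=2|s-t|^\alpha$. We write $\Hcal_\alpha=\Hcal_{\alpha,1}$. Its only known values are $\Hcal_1=1$ and $\Hcal_2=\pi^{-1/2}$.

Much effort has gone into bounding this constant, and the rough end $\alpha\to0$ has proved the hardest. \citet{Shao1996} showed that $(\Hcal_\alpha)^\alpha/\alpha$ lies asymptotically between $1/4$ and about $51$. \citet{Debicki2003} gave another lower bound, and \citet{Borovkov2018} reduced the upper constant. It was long conjectured that $\Hcal_\alpha=1/\Gamma(1/\alpha)$, which would give the limit $e$. The simulations of \citet{Dieker2014} cast doubt on that formula, and \citet{Harper2017} disproved it by showing that $\Hcal_\alpha\ge(1.1527)^{1/\alpha}/\Gamma(1/\alpha)$ for small $\alpha$. As far as we know, even the limit of $(\Hcal_\alpha)^\alpha/\alpha$ has not been found. A parallel question concerns the expected supremum on $[0,1]$ of fractional Brownian motion with Hurst index $H\to0$. \citet{Borovkov2017} proved that it has order $H^{-1/2}$. \citet{Borovkov2018} and \citet{Bisewski2023} improved the bounds without making the constants match.

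We answer both questions by estimating the left side of \eqref{eq:pickands} uniformly in $x$ and $\alpha$. The argument has three parts: (1) a decomposition of the field over spatial scales, under which the normalized distance to the level $x$ is a time-homogeneous diffusion; (2) an eigenfunction of that diffusion, which gives the upper bound; and (3) a martingale that changes eigenfunction when the diffusion first reaches a barrier, which gives a matching lower bound.

Several of the tools have a history. Building self-similar fields from balls of all sizes goes back at least to \citet{Takenaka1991}. Martingales indexed by scale are the basis of multiplicative chaos \citep{Kahane1985}, where killing at a barrier is the standard way to treat the critical case \citep{Duplantier2014}. Parabolic cylinder functions were applied to square-root boundaries by \citet{Breiman1967} and \citet{Shepp1967}. Fractional Brownian motion is known to resemble a log-correlated field as $H\to0$ \citep{Fyodorov2016,Neuman2018}. For time-inhomogeneous branching Brownian motion and related models, a cube-root correction to the maximum was discovered by \citet{Fang2012}, and its Airy coefficient was identified by \citet{Nolen2015}, \citet{Mallein2015} and \citet{Maillard2016}. Our Airy term has the same origin, although the proofs do not use those results.

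This paper makes three contributions. First, it gives the order of $\Hcal_{\alpha,d}$ as $\alpha\to0$ in every dimension, including the exponential rate, the Airy correction and the power of $\alpha$. Second, it gives the excursion probability up to a constant factor for a class of rough fields that need not be stationary. As a result, the approximation \eqref{eq:pickands} has the right order only when $x$ is at least of order $1/\alpha$, whereas the maximum is of order $\alpha^{-1/2}$. Third, it locates the maximum within $O(\alpha^{1/2})$, which yields the expansion for fractional Brownian motion.

Section~\ref{sec:method} describes the construction, Section~\ref{sec:theory} states the results, and Section~\ref{sec:discussion} lists what remains open. Complete proofs are in the supplement that follows.

\section{Method}\label{sec:method}

The dimension $d\ge1$ is fixed, and we measure roughness by
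\[
k=2d/\alpha,
\]
which need not be an integer. Throughout, $\alpha$ is below a threshold $\alpha_0(d)\le1/2$, so that $k$ is large. The letters $c$ and $C$ stand for positive constants whose values may change. They depend only on $d$ and, where it is present, on the constant $L$ of Assumption~\ref{ass:cov}. The same applies to $O(\cdot)$, and $A\asymp B$ means $cB\le A\le CB$.

\subsection{Motivation}\label{sec:mov}

We begin with a heuristic, which is not used in the proofs. Suppose a field with unit variance is revealed from coarse to fine scales, so that variance $e^{-\tau}$ is still hidden at time $\tau$. The hidden part has correlation length about $e^{-\tau/\alpha}$. The unit cube therefore holds about $e^{k\tau/2}$ cells with independent futures.

In each cell, consider the distance from the revealed value to the level $x$, in units of the hidden standard deviation. This distance tends to drift off to infinity, while the cells multiply at rate $k/2$. There is a critical distance at which the two effects balance. A cell that comes within it has a fair chance of containing a point where the field reaches $x$. The excursion probability should thus be comparable to the expected number of cells that arrive at the critical distance for the first time.

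\subsection{Decomposition over scales}\label{sec:scales}

Let $B\subset\Rb^d$ be a ball of diameter one and put $K(t)=|B\cap(B+t)|/|B|$. The function $K$ is radial and positive definite, takes values in $[0,1]$, and vanishes for $|t|\ge1$. Let $\{Z_\tau(t):0\le\tau\le\infty,\ t\in\Rb^d\}$ be the centered Gaussian field with
\begin{equation}\label{eq:Z}
\cov\{Z_\tau(s),Z_\sigma(t)\}=\int_0^{\tau\wedge\sigma}K\{e^{u/\alpha}(s-t)\}\,e^{-u}\,du .
\end{equation}
It has independent increments in $\tau$, and $Z=Z_\infty$ is stationary with unit variance. For a level $x$, define
\[
\xi_\tau(t)=e^{\tau/2}\{x-Z_\tau(t)\}.
\]
At a fixed location, $Z_\tau=\int_0^\tau e^{-u/2}d\beta_u$ for a standard Brownian motion $\beta$. Hence
\begin{equation}\label{eq:xi}
d\xi_\tau=\tfrac12\xi_\tau\,d\tau-d\beta_\tau,\qquad \xi_0=x .
\end{equation}
This diffusion has generator $\Acal f(x)=\{f''(x)+xf'(x)\}/2$. We write $E_x$ for expectation when it starts at $x$, and $T(b)$ for the first time it hits $b$.

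\subsection{The tail function}\label{sec:phi}

For real $\nu$ and $x$, let
\begin{equation}\label{eq:phi}
\phi_\nu(x)=\frac1{i\sqrt{2\pi}}\int_{1-i\infty}^{1+i\infty}w^\nu e^{w^2/2-xw}\,dw .
\end{equation}
This real function equals $e^{-x^2/4}D_\nu(x)$, where $D_\nu$ is the parabolic cylinder function. For an integer $\nu\ge0$, it is $e^{-x^2/2}$ times the monic Hermite polynomial of degree $\nu$. Differentiation and integration by parts in \eqref{eq:phi} give
\begin{equation}\label{eq:rec}
\phi_\nu'=-\phi_{\nu+1},\qquad \phi_{\nu+1}(x)=x\phi_\nu(x)-\nu\phi_{\nu-1}(x),\qquad \Acal\phi_\nu=-\frac{\nu+1}2\,\phi_\nu ,
\end{equation}
the third identity being a consequence of the first two. Moving the contour to $\Real w=x>0$ shows that $\phi_\nu(x)=e^{-x^2/2}E(x+iN)^\nu$ with $N$ standard normal. For fixed $\nu$, therefore,
\begin{equation}\label{eq:infty}
\phi_\nu(x)\sim x^\nu e^{-x^2/2}\qquad(x\to\infty).
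\end{equation}
Let $z_\nu$ be the largest real zero of $\phi_\nu$. For large $\nu$ it exists and satisfies $z_\nu<z_{\nu+1}$; see Lemmas~\ref{lem:airy} and~\ref{lem:local}. The eigenvalue of $\phi_{k-1}$ cancels the growth rate $k/2$ of the number of cells. The last local maximum of this function, at $z_k$, is the critical distance of Section~\ref{sec:mov}.

\subsection{A martingale with two phases}\label{sec:mart}

For the lower bound we apply the second moment method to a spatial integral of martingales. The natural choice $e^{k\tau/2}\phi_{k-1}(\xi_\tau)$ has the right dependence on $x$, but it grows at exactly the critical rate. We therefore use it only until the diffusion comes close to $z_k$, and then pass to an eigenfunction with a slightly smaller rate.

Set $b_1=z_{k+6}$, $b_2=z_{k-8}$ and $T_j=T(b_j)$. For $x\ge b_1$, define
\begin{equation}\label{eq:M}
M_\tau=
\begin{cases}
e^{k\tau/2}\phi_{k-1}(\xi_\tau), & \tau\le T_1,\\[4pt]
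e^{kT_1/2}\phi_{k-1}(b_1)\;e^{(k-7)(\tau-T_1)/2}\,\dfrac{\phi_{k-8}(\xi_\tau)}{\phi_{k-8}(b_1)}, & T_1<\tau<T_2,\\[8pt]
0, & \tau\ge T_2 .
\end{cases}
\end{equation}
The process $M$ is nonnegative, continuous, and bounded on bounded time intervals. By \eqref{eq:rec} and It\^o's formula, it is a martingale with mean $\phi_{k-1}(x)$. We write $M_\tau(t)$ for the copy driven by $\xi_\tau(t)$.

\section{Asymptotic Results}\label{sec:theory}

Let $-\fa=-2.33810\ldots$ be the largest zero of the Airy function $\Ai$. Lemma~\ref{lem:airy} gives
\begin{equation}\label{eq:zk}
z_k=2\sqrt k-\fa\,k^{-1/6}+O(k^{-1/2}).
\end{equation}
Our tail bounds apply to the following class of fields.

\begin{assumption}[Roughness]\label{ass:cov}
The field $\{Y(t):t\in[0,1]^d\}$ is centered, continuous and Gaussian with unit variance. For some $L\ge1$ and all $s,t\in[0,1]^d$,
\[
(|s-t|/L)^\alpha\le 1-\cov\{Y(s),Y(t)\}\le (L|s-t|)^\alpha .
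\]
\end{assumption}

Assumption~\ref{ass:cov} allows distances to be distorted by a bounded factor and does not require stationarity. On the line it holds with $L=1$ for the covariance $(1-|t|^\alpha)_+$. In every dimension it holds with $L=e^{2d}$ for the field $Z$ of Section~\ref{sec:scales}; see Lemma~\ref{lem:cov}. We write $Y^*=\sup_{t\in[0,1]^d}Y(t)$.

\begin{thm}\label{thm:main}
For every $d\ge1$ and $0<\alpha\le\alpha_0(d)$, with $k=2d/\alpha$,
\[
\Hcal_{\alpha,d}\asymp\frac1{\phi_{k-1}(z_k)}\asymp k^{2/3}\Big(\frac{e^3}k\Big)^{k/2}\exp(-\fa k^{1/3}).
\]
\end{thm}

For $d=1$, Theorem~\ref{thm:main} gives $(\Hcal_\alpha)^\alpha/\alpha\to e^3/2=10.04\ldots$. Equivalently, $\{\Gamma(1/\alpha)\Hcal_\alpha\}^\alpha\to e^2/2=3.69\ldots$, to be compared with the lower bound $1.1527$ of \citet{Harper2017}. The theorem is obtained in Section~\ref{sec:S1} by letting $x\to\infty$ in the next result.

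\begin{thm}\label{thm:tail}
Under Assumption~\ref{ass:cov}, for $0<\alpha\le\alpha_0(d)$ and all $x\ge z_k$,
\[
P(Y^*\ge x)\asymp\frac{\phi_{k-1}(x)}{\phi_{k-1}(z_k)} .
\]
\end{thm}

The constants in Theorem~\ref{thm:tail} depend on neither $x$ nor $\alpha$. We can therefore read off the levels at which the classical approximation has the right order.

\begin{cor}\label{cor:range}
In the setting of Theorem~\ref{thm:tail}, for all $x\ge2\sqrt k$,
\[
c\exp\Big(-\frac{4k^2}{x^2}\Big)\le\frac{P(Y^*\ge x)}{\Hcal_{\alpha,d}\,x^{k-1}e^{-x^2/2}}\le C\exp\Big(-\frac{k^2}{3x^2}\Big).
\]
\end{cor}

We next locate the maximum. Let $B^H$ be the fractional Brownian field on $\Rb^d$, with $B^H(0)=0$ and $\Var\{B^H(s)-B^H(t)\}=|s-t|^{2H}$.

\begin{thm}\label{thm:max}
(i) In the setting of Theorem~\ref{thm:tail}, for all $y\ge0$,
\[
P\big(|Y^*-z_k|>y/\sqrt k\big)\le Ce^{-y/4}.
\]
(ii) As $H\to0$,
\[
E\sup_{t\in[0,1]^d}B^H(t)=\Big(\frac{2d}H\Big)^{1/2}-\frac{\fa}{\sqrt2}\Big(\frac Hd\Big)^{1/6}+O(H^{1/2}).
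\]
\end{thm}

\begin{remark}
Consider a test that rejects at every location where $Y(t)$ exceeds a common cutoff. By Theorem~\ref{thm:max}(i), the cutoff with a fixed familywise error rate in $(0,1)$ is $z_k+O(k^{-1/2})\sim2\sqrt k$. Equating the right side of \eqref{eq:pickands} to that rate, with $\lambda\asymp1$, and taking the largest root gives a cutoff asymptotic to $\gamma\sqrt k$ instead. Here $\gamma=2.12\ldots$ solves $\gamma^2-\log\gamma^2=3$. By Theorem~\ref{thm:max}(i) again, the true error rate of that cutoff is exponentially small in $k$.
\end{remark}

\section{Discussion}\label{sec:discussion}

We have found the order of the Pickands constant as $\alpha\to0$. Up to a bounded factor, it is the reciprocal of the value of $\phi_{k-1}$ at its last local maximum. The same function describes the upper tail of the maximum of a rough field, including the range where the classical formula is far from the truth.

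Two questions remain. First, we have not shown that $\Hcal_{\alpha,d}\,\phi_{k-1}(z_k)$ converges, only that it stays between two positive constants. A limit would presumably involve the tail of critical multiplicative chaos. Second, our constants depend on $d$, so the case of fixed $\alpha$ and growing dimension is not covered, although $k$ is large there as well.

\clearpage
\setcounter{section}{0}
\renewcommand{\thesection}{S.\arabic{section}}
\section*{Supplementary Material}

Section~\ref{sec:S1} derives Theorems~\ref{thm:main} and~\ref{thm:tail} from two main lemmas. Section~\ref{sec:S2} proves these with the help of four preliminary lemmas, which are proved in Section~\ref{sec:S3}. Section~\ref{sec:S4} treats Corollary~\ref{cor:range} and Theorem~\ref{thm:max}.

Besides \eqref{eq:pickands}, we use two comparison inequalities for centered continuous Gaussian fields $U$ and $V$ on a compact set \citep[Section~2.2]{Adler2007}. Slepian's inequality states that if the variances agree and $\cov\{U(s),U(t)\}\ge\cov\{V(s),V(t)\}$ for all $s,t$, then $\sup U$ is stochastically smaller than $\sup V$. The Sudakov--Fernique inequality states that if $\Var\{U(s)-U(t)\}\le\Var\{V(s)-V(t)\}$ for all $s,t$, then $E\sup U\le E\sup V$.

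\section{Proofs of Theorems \ref{thm:main} and \ref{thm:tail}}\label{sec:S1}

The two main lemmas give the two directions of Theorem~\ref{thm:tail}. Let $Q=[0,d^{-1/2}]^d$, a cube of diameter one.

\begin{lemma}\label{lem:upper}
Under Assumption~\ref{ass:cov}, $P(Y^*\ge x)\le C\phi_{k-1}(x)/\phi_{k-1}(z_k)$ for all $x\ge z_k$.
\end{lemma}

\begin{lemma}\label{lem:lower}
The field $Z$ satisfies $P(\sup_QZ\ge x)\ge c\,\phi_{k-1}(x)/\phi_{k-1}(z_k)$ for all $x\ge z_k$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
The upper bound is Lemma~\ref{lem:upper}. For the lower bound, put $\ell=e^{-2d}/L$. Lemma~\ref{lem:cov} gives
\[
1-\cov\{Z(\ell s),Z(\ell t)\}\le(|s-t|/L)^\alpha\le1-\cov\{Y(s),Y(t)\}.
\]
By Slepian's inequality,
\begin{equation}\label{eq:dom}
P(Y^*\ge x)\ge P\Big(\sup_{[0,\ell]^d}Z\ge x\Big)\qquad(x\in\Rb).
\end{equation}
The cube $Q$ is covered by $\lceil1/\ell\rceil^d$ translates of $[0,\ell]^d$. By stationarity, the right side of \eqref{eq:dom} is at least $\lceil1/\ell\rceil^{-d}P(\sup_QZ\ge x)$, and Lemma~\ref{lem:lower} applies.
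\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:cov}, the field $Z$ satisfies Assumption~\ref{ass:cov} with $L=e^{2d}$, and it satisfies \eqref{eq:pickands} with some $\lambda\in[1,e^{2d}]$. Apply Theorem~\ref{thm:tail} to $Z$, divide by $x^{k-1}e^{-x^2/2}$, and let $x\to\infty$ with $\alpha$ fixed. In view of \eqref{eq:infty}, this gives $\Hcal_{\alpha,d}\asymp1/\phi_{k-1}(z_k)$. Since $\phi_k(z_k)=0$, the identities \eqref{eq:rec} give $\phi_{k-1}(z_k)=\phi_k'(z_k)/k$. The explicit formula now follows from Lemma~\ref{lem:airy}.
\end{proof}

\section{Proofs of Lemmas \ref{lem:upper} and \ref{lem:lower}}\label{sec:S2}

\subsection{Notation and Preliminary Lemmas}

Let $r$ be the covariance function of $Z$, and put
\[
m_\nu=\phi_\nu(z_{\nu+1}),\qquad R_\nu(x)=-\frac{\phi_\nu'(x)}{\phi_\nu(x)}=\frac{\phi_{\nu+1}(x)}{\phi_\nu(x)}\quad(x>z_\nu).
\]
Lemma~\ref{lem:cov} concerns the field $Z$. Lemmas~\ref{lem:airy} and~\ref{lem:local} describe $\phi_\nu$ near its largest zero, on the scales $\nu^{-1/6}$ and $\nu^{-1/2}$ respectively. Lemma~\ref{lem:diff} contains the two estimates that we need for the diffusion \eqref{eq:xi}.

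\begin{lemma}\label{lem:cov}
For $\alpha\le1/2$ there is $\lambda\in[1,e^{2d}]$ such that $1-r(t)\sim|\lambda t|^\alpha$ as $t\to0$ and
\[
(|t|\wedge1)^\alpha\le1-r(t)\le|\lambda t|^\alpha\qquad(t\in\Rb^d).
\]
Moreover, $r(t)=0$ for $|t|\ge1$, and $Z_\tau(t)$ has a version that is jointly continuous on $[0,\infty]\times\Rb^d$. In particular, $Z$ satisfies Assumption~\ref{ass:cov} with $L=e^{2d}$.
\end{lemma}

\begin{lemma}\label{lem:airy}
For all large $\nu$, the function $\phi_\nu$ has a largest real zero $z_\nu$, and
\[
z_\nu=2\sqrt\nu-\fa\nu^{-1/6}+O(\nu^{-1/2}),\qquad
\phi_\nu'(z_\nu)\asymp\nu^{1/3}(\nu/e^3)^{\nu/2}\exp(\fa\nu^{1/3}).
\]
\end{lemma}

Lemma~\ref{lem:airy} is classical \citep{Olver1959}. We include a short proof for completeness.

\begin{lemma}\label{lem:local}
The following hold for all large $\nu$.

(a) We have $z_\nu<z_{\nu+1}$, and $R_\nu$ is positive and increasing on $(z_{\nu+1},\infty)$.

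(b) For each integer $1\le j\le14$, we have $\phi_\nu(z_{\nu+j})\asymp m_\nu$, and $\sqrt\nu\,(z_{\nu+j}-z_\nu)\to j$ as $\nu\to\infty$. Also $m_\nu\asymp\sqrt\nu\,m_{\nu-1}$.

(c) We have $R_\nu(x)^2\ge0.7(\nu+1)$ for all $x\ge z_{\nu+7}$.
\end{lemma}

\begin{lemma}\label{lem:diff}
Let $\nu$ be large and $x\ge b$.

(a) If $b>z_\nu$, then $E_x\{e^{(\nu+1)T(b)/2};\,T(b)<\infty\}\le\phi_\nu(x)/\phi_\nu(b)$.

(b) If $b=z_{\nu+7}$, then
\[
E_x\int_0^{T(b)}e^{(\nu+1)\sigma/2}\phi_\nu(\xi_\sigma)^{3/2}\,d\sigma\le\frac{80}{\nu+1}\,\phi_\nu(b)^{1/2}\phi_\nu(x).
\]
\end{lemma}

\subsection{Detailed Proofs of the Two Main Lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
Split $[0,1]^d$ into $\lceil L\sqrt d\rceil^d$ cubes of diameter at most $1/L$, and let $F$ be a finite subset of one of them. By continuity of $Y$ and of $\phi_{k-1}$, it is enough to prove that
\begin{equation}\label{eq:finite}
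P\Big(\max_FY>x\Big)\le2^d\,\frac{\phi_{k-1}(x)}{\phi_{k-1}(z_k)}\qquad(x>z_k).
\end{equation}

Partition the cube containing $F$ dyadically, so that generation $j$ has $2^{dj}$ cells of diameter at most $2^{-j}/L$. Put $\tau_j=j\alpha\log2$, and note that $2^{dj}=e^{k\tau_j/2}$. Attach an independent Brownian motion to each cell. For $t\in F$, let $\beta^t$ be the Brownian motion whose increments on $(\tau_{j-1},\tau_j]$ are taken from the cell of generation $j$ containing $t$. Set $U_\tau(t)=\int_0^\tau e^{-u/2}d\beta^t_u$.

Each $U_\infty(t)$ has unit variance. If $j\ge0$ is the last generation in which two distinct points $s$ and $t$ share a cell, then
\[
\cov\{U_\infty(s),U_\infty(t)\}=1-e^{-\tau_j}=1-2^{-j\alpha}\le\cov\{Y(s),Y(t)\}.
\]
Slepian's inequality thus allows us to replace $Y$ by $U_\infty$ in \eqref{eq:finite}.

For each $t\in F$, the process $e^{\tau/2}\{x-U_\tau(t)\}$ is a copy of \eqref{eq:xi}. If $U_\infty(t)>x$, this process is eventually negative, so it hits $z_k\in(0,x)$. Whether the first hit occurs during $(\tau_{j-1},\tau_j]$ depends on $t$ only through its cell of generation $j$. A union bound over generations and cells gives
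\[
P\Big(\max_FU_\infty>x\Big)\le\sum_{j\ge1}2^{dj}P\{\tau_{j-1}<T(z_k)\le\tau_j\}\le2^dE_x\{e^{kT(z_k)/2};\,T(z_k)<\infty\},
\]
where we used $2^{dj}=2^de^{k\tau_{j-1}/2}$. Lemma~\ref{lem:diff}(a) with $\nu=k-1$ yields \eqref{eq:finite}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Write $\phi=\phi_{k-1}$. We shall prove that
\begin{equation}\label{eq:goal}
P\Big(\sup_QZ\ge x\Big)\ge c\,\phi(x)/\phi(b_1)\qquad(x\ge b_1).
\end{equation}
This is sufficient, since $\phi$ decreases on $[z_k,\infty)$ by Lemma~\ref{lem:local}(a). For $x\ge b_1$ we use $\phi(b_1)\le\phi(z_k)$. For $z_k\le x\le b_1$ we apply \eqref{eq:goal} at $b_1$ and use $\phi(x)\le\phi(z_k)$.

Fix $x\ge b_1$ and let $W_\tau=\int_QM_\tau(t)\,dt$, with $M$ as in \eqref{eq:M}. Then $EW_\tau=|Q|\phi(x)$.

(i) We first bound $EW_\tau^2$ in terms of a single diffusion. The function $v(\sigma)=EM_\sigma^2$ is nondecreasing because $M$ is a martingale. Take distinct $s,t\in Q$ and put $\sigma=\alpha\log(1/|s-t|)\ge0$. Let $\Fcal_\sigma$ be generated by $\{Z_u(\cdot):u\le\sigma\}$. For $u\ge\sigma$ the kernel in \eqref{eq:Z} vanishes at $s-t$. The increments after time $\sigma$ at the locations $s$ and $t$ are therefore independent of each other, and jointly independent of $\Fcal_\sigma$.

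For $\tau\ge\sigma$, it follows that $M_\tau(s)$ and $M_\tau(t)$ are conditionally independent given $\Fcal_\sigma$. By the martingale property and the Cauchy--Schwarz inequality,
\[
E\{M_\tau(s)M_\tau(t)\}=E\{M_\sigma(s)M_\sigma(t)\}\le v(\sigma).
\]
For $\tau<\sigma$, the left side is at most $v(\tau)\le v(\sigma)$. The ball of radius $e^{-\sigma/\alpha}$ has volume proportional to $e^{-k\sigma/2}$, so integration over $s$ and $t$ gives
\begin{equation}\label{eq:second}
\sup_{\tau<\infty}EW_\tau^2\le CI,\qquad I=\frac k2\,E\int_0^\infty e^{-k\sigma/2}M_\sigma^2\,d\sigma .
\end{equation}

(ii) We next show that $I\le C\phi(b_1)\phi(x)$. Write $I=I_1+I_2$ for the contributions of $\sigma\le T_1$ and $\sigma>T_1$. Before $T_1$ we have $\phi(\xi_\sigma)\le\phi(b_1)$. Since $b_1=z_{(k-1)+7}$, Lemma~\ref{lem:diff}(b) with $\nu=k-1$ gives
\[
I_1=\frac k2\,E_x\int_0^{T_1}e^{k\sigma/2}\phi(\xi_\sigma)^2d\sigma\le40\,\phi(b_1)\phi(x).
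\]
By the strong Markov property at $T_1$ and Lemma~\ref{lem:diff}(a),
\[
I_2=E_x(e^{kT_1/2};\,T_1<\infty)\,\phi(b_1)^2J\le\phi(b_1)\phi(x)\,J,
\]
where
\[
J=\frac{k}{2\phi_{k-8}(b_1)^2}\,E_{b_1}\int_0^{T_2}e^{(k-14)\sigma/2}\phi_{k-8}(\xi_\sigma)^2\,d\sigma .
\]

To bound $J$, put $\chi=\phi_{k-15}$ and let $u\ge b_2=z_{k-8}$. The functions $\phi_{k-16},\ldots,\phi_{k-8}$ are nonnegative at $u$. The recurrence in \eqref{eq:rec} thus gives $\phi_{\nu+1}(u)\le u\phi_\nu(u)$ for $\nu=k-15,\ldots,k-9$, and so $0\le\phi_{k-8}(u)\le u^7\chi(u)$.

Now $b_2=z_{(k-15)+7}$. By Lemma~\ref{lem:local}(c), the logarithmic derivative $14/u-R_{k-15}(u)/2$ of $u^{14}\chi(u)^{1/2}$ is negative on $[b_2,\infty)$ for large $k$. Consequently,
\[
\phi_{k-8}(u)^2\le b_2^{14}\chi(b_2)^{1/2}\chi(u)^{3/2}\qquad(u\ge b_2).
\]
Apply Lemma~\ref{lem:diff}(b) with $\nu=k-15$, whose rate $(\nu+1)/2$ equals the rate $(k-14)/2$ in $J$. Using also $\chi(b_1)\le\chi(b_2)$, we obtain
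\[
J\le\frac{40k}{k-14}\Big\{\frac{b_2^7\,\chi(b_2)}{\phi_{k-8}(b_1)}\Big\}^2 .
\]
Here $b_2\asymp\sqrt k$ by Lemma~\ref{lem:airy}. Lemma~\ref{lem:local}(b) gives $\chi(b_2)\asymp m_{k-15}$ and $\phi_{k-8}(b_1)\asymp m_{k-8}\asymp k^{7/2}m_{k-15}$. Hence $J\le C$, which proves the bound on $I$.

(iii) Finally, we return to the field. By \eqref{eq:second}, part (ii) and the Paley--Zygmund inequality, for every $\tau<\infty$,
\[
P(W_\tau>EW_\tau/2)\ge\frac{(EW_\tau)^2}{4EW_\tau^2}\ge c\,\frac{\phi(x)}{\phi(b_1)} .
\]
On this event some $t\in Q$ has $M_\tau(t)>\phi(x)/2$. By \eqref{eq:infty} and \eqref{eq:M}, there is a number $A_k$, not depending on $\tau$, with $M_\tau\le A_k\exp(k\tau/2-\xi_\tau^2/4)$. For that $t$ we thus have $\xi_\tau(t)^2\le2k\tau+4\log\{2A_k/\phi(x)\}$.

Since $Z_\tau(t)=x-e^{-\tau/2}\xi_\tau(t)$, the event implies $\sup_QZ_\tau\ge x-\delta_\tau$, where $\delta_\tau$ is deterministic and tends to zero as $\tau\to\infty$ with $k$ and $x$ fixed. By Lemma~\ref{lem:cov}, $Z_\tau\to Z$ uniformly on $Q$ almost surely. So $\sup_QZ\ge x$ whenever the event occurs for infinitely many integers $\tau$. The reverse Fatou lemma gives \eqref{eq:goal}.
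\end{proof}

\section{Proofs of Lemmas \ref{lem:cov}--\ref{lem:diff}}\label{sec:S3}

\begin{proof}[Proof of Lemma~\ref{lem:cov}]
Write $K(\rho)$ for the value of $K$ at distance $\rho$. For $\rho\le1$, two balls of diameter one with centers at distance $\rho$ share a ball of diameter $1-\rho$. Hence $0\le1-K(\rho)\le1-(1-\rho)^d\le d\cdot\rho$.

Formula \eqref{eq:Z} gives $r(t)=0$ for $|t|\ge1$. For $0<|t|\le1$, the substitution $\rho=e^{u/\alpha}|t|$ gives
\[
1-r(t)=|t|^\alpha\Big[1+\alpha\int_{|t|}^1\{1-K(\rho)\}\rho^{-1-\alpha}\,d\rho\Big].
\]
As $|t|$ decreases from $1$ to $0$, the bracket increases from $1$ to a limit that is at most $1+\alpha d/(1-\alpha)\le e^{2\alpha d}$. Calling this limit $\lambda^\alpha$ proves the claims about $r$. Assumption~\ref{ass:cov} follows because $|t|\wedge1\ge|t|/\sqrt d$ for $|t|\le\sqrt d$. Lastly,
\[
E\{Z_\tau(s)-Z_\sigma(t)\}^2\le2|e^{-\tau}-e^{-\sigma}|+4|\lambda(s-t)|^\alpha ,
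\]
so Kolmogorov's criterion applies to this Gaussian field in the variables $(e^{-\tau},t)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:airy}]
Put $\varepsilon=\nu^{-1/3}\le1$ and $x=2\sqrt\nu+y\nu^{-1/6}$, and substitute $w=\sqrt\nu(1+\varepsilon s)$ in \eqref{eq:phi}. Deform the contour to the path $\gamma$ formed by the rays $\arg s=\mp\pi/3$. This is permitted because $e^{w^2/2}$ has Gaussian decay in the sectors swept out. With $G(\zeta)=\log(1+\zeta)-\zeta+\zeta^2/2$, we find
\begin{equation}\label{eq:airy}
\phi_\nu(x)=\sqrt{2\pi}\,\nu^{1/6}(\nu/e^3)^{\nu/2}e^{-y\nu^{1/3}}A_\nu(y),\qquad
A_\nu(y)=\frac1{2\pi i}\int_\gamma e^{\nu G(\varepsilon s)-ys}\,ds .
\end{equation}
Replacing $\nu G(\varepsilon s)$ by $s^3/3$ turns $A_\nu$ into $\Ai$.

We have $G'(\zeta)=\zeta^2/(1+\zeta)$. On the two rays, $|1+\zeta|\ge1$ and $\Real\{1/(1+\zeta)\}\ge1/(2+2|\zeta|)$. Integrating along the rays gives, for $s\in\gamma$,
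\[
|\nu G(\varepsilon s)-s^3/3|\le\frac{\varepsilon|s|^4}4,\qquad \Real\{\nu G(\varepsilon s)\}\le-\frac{|s|^3}{6(1+|s|)} .
\]
The second bound also holds for $\Real(s^3/3)$. Therefore $A_\nu=\Ai+O(\varepsilon)$ and $A_\nu'=\Ai'+O(\varepsilon)$, uniformly on $[-3,1]$. The only zero of $\Ai$ in this interval is $-\fa$, and $\Ai'(-\fa)>0$. For large $\nu$, then, $A_\nu$ has exactly one zero $y_\nu$ there, with $y_\nu=-\fa+O(\varepsilon)$ and $A_\nu'(y_\nu)\asymp1$.

There is no zero with $y\ge1$. Indeed, by \eqref{eq:rec} the function $D(x)=e^{x^2/4}\phi_\nu(x)$ satisfies $D''=(x^2/4-\nu-1/2)D$, and the coefficient is positive for $y\ge1$. By \eqref{eq:infty}, $D$ is eventually positive and tends to zero. To the right of a last zero in this range, $D$ would be positive and convex while vanishing at both ends, which is impossible.

Thus $z_\nu=2\sqrt\nu+y_\nu\nu^{-1/6}$. Differentiating \eqref{eq:airy} at this point and using $-y_\nu\nu^{1/3}=\fa\nu^{1/3}+O(1)$ gives the estimate for $\phi_\nu'(z_\nu)$.
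\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
(a) Since $\phi_\nu(x)=\int_x^\infty\phi_{\nu+1}$, the function $\phi_\nu$ is positive on $[z_{\nu+1},\infty)$. Hence $z_\nu<z_{\nu+1}$, and $R_\nu>0$ on $(z_{\nu+1},\infty)$. By \eqref{eq:rec}, on $(z_\nu,\infty)$,
\begin{equation}\label{eq:riccati}
R_\nu'=R_\nu^2-xR_\nu+\nu+1,\qquad R_\nu''=(2R_\nu-x)R_\nu'-R_\nu .
\end{equation}
The second identity shows that $R_\nu'$, multiplied by a positive integrating factor, decreases on $(z_{\nu+1},\infty)$. If $R_\nu'$ were nonpositive at some point of this interval, it would stay so from there on. This contradicts $R_\nu(x)\sim x$, which follows from \eqref{eq:infty}.

(b) The function $g_\nu(y)=\sqrt\nu\,\phi_\nu(z_\nu+y/\sqrt\nu)/\phi_\nu'(z_\nu)$ solves
\[
g_\nu''+\Big(\frac{z_\nu}{\sqrt\nu}+\frac y\nu\Big)g_\nu'+\Big(1+\frac1\nu\Big)g_\nu=0,\qquad g_\nu(0)=0,\quad g_\nu'(0)=1 .
\]
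By Lemma~\ref{lem:airy}, the two coefficients tend to $2$ and $1$ locally uniformly. So $g_\nu$ and $g_\nu'$ converge locally uniformly to $ye^{-y}$ and its derivative. In particular,
\begin{equation}\label{eq:Rlimit}
\nu^{-1/2}R_\nu(z_\nu+y/\sqrt\nu)\to1-1/y
\end{equation}
locally uniformly in $y>0$.

By the first identity in \eqref{eq:riccati}, $R_\nu'>0$ at each zero of $R_\nu$. Thus $z_{\nu+1}$ is the only zero of $R_\nu$ in $(z_\nu,\infty)$, and \eqref{eq:Rlimit} forces $\sqrt\nu(z_{\nu+1}-z_\nu)\to1$. Summing $j$ such increments gives $\sqrt\nu(z_{\nu+j}-z_\nu)\to j$. It follows that
\[
\phi_\nu(z_{\nu+j})\sim je^{-j}\,\phi_\nu'(z_\nu)/\sqrt\nu .
\]
Comparison with the case $j=1$ shows that $\phi_\nu(z_{\nu+j})\asymp m_\nu\asymp\phi_\nu'(z_\nu)/\sqrt\nu$. Finally, $\phi_\nu'(z_\nu)=\nu m_{\nu-1}$ by \eqref{eq:rec}.

(c) By part (b) and \eqref{eq:Rlimit}, $R_\nu(z_{\nu+7})^2/(\nu+1)\to36/49>0.7$. The monotonicity in part (a) extends the bound to $x\ge z_{\nu+7}$.
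\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:diff}]
Write $f=\phi_\nu$, $\theta=(\nu+1)/2$ and $T=T(b)$. On $[b,\infty)$, the function $f$ is positive, and $f$ and $f'$ are bounded. Since $\Acal f=-\theta f$, It\^o's formula gives
\begin{equation}\label{eq:stop}
E_x\{e^{\theta(\tau\wedge T)}f(\xi_{\tau\wedge T})\}=f(x).
\end{equation}
Keeping only the event $\{T\le\tau\}$ and letting $\tau\to\infty$ proves (a).

For (b), Lemma~\ref{lem:local}(c) gives $R_\nu^2\ge1.4\,\theta$ on $[b,\infty)$. On that interval,
\[
(\Acal+\theta)f^{3/2}=\Big(\frac38R_\nu^2-\frac\theta2\Big)f^{3/2}\ge\frac\theta{40}\,f^{3/2}.
\]
Apply It\^o's formula to $e^{\theta\sigma}f(\xi_\sigma)^{3/2}$. Using $f\le f(b)$ on $[b,\infty)$ and then \eqref{eq:stop}, we get
\[
\frac\theta{40}\,E_x\int_0^{\tau\wedge T}e^{\theta\sigma}f(\xi_\sigma)^{3/2}d\sigma
\le E_x\{e^{\theta(\tau\wedge T)}f(\xi_{\tau\wedge T})^{3/2}\}\le f(b)^{1/2}f(x).
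\]
Letting $\tau\to\infty$ proves (b).
\end{proof}

\section{Proofs of Corollary \ref{cor:range} and Theorem \ref{thm:max}}\label{sec:S4}

Both proofs use that $z_{k+6}<2\sqrt k$ for large $k$, which follows from Lemma~\ref{lem:airy}.

\begin{proof}[Proof of Corollary~\ref{cor:range}]
By Theorems~\ref{thm:main} and~\ref{thm:tail}, the ratio in the corollary has the same order as $\Lambda(x)=\phi_{k-1}(x)/(x^{k-1}e^{-x^2/2})$. The recurrence in \eqref{eq:rec} reads $R_\nu(u)=u-\nu/R_{\nu-1}(u)$. Applying it twice and using $\Lambda(\infty)=1$, we obtain
\[
-\log\Lambda(x)=\int_x^\infty\frac{(k-1)(k-2)}{u\,R_{k-2}(u)R_{k-3}(u)}\,du .
\]
For $\nu\in\{k-2,k-3\}$ and $u\ge2\sqrt k$, Lemma~\ref{lem:local}(c) gives $0<\nu/R_{\nu-1}(u)\le1.2\sqrt k\le0.6u$. Hence $0.4u\le R_\nu(u)\le u$. For large $k$, the integral therefore lies between $k^2/(3x^2)$ and $4k^2/x^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
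(i) By Lemma~\ref{lem:local}, we have $b_1-z_k\le7/\sqrt k$ and $R_{k-1}\ge\sqrt k/2$ on $[b_1,\infty)$. Lemma~\ref{lem:upper} then gives $P(Y^*>z_k+y/\sqrt k)\le Ce^{-y/2}$.

For the lower tail, \eqref{eq:dom} allows us to replace $Y^*$ by $S=\sup_{[0,\ell]^d}Z$. Let $y>0$, and put $\tau=y/(2k)$ and $\rho=e^{\tau/\alpha}=e^{y/(4d)}$. By \eqref{eq:Z}, the field $V=Z-Z_\tau$ is independent of $Z_\tau$ and has the law of $e^{-\tau/2}Z(\rho\,\cdot)$.

The cube $[0,\ell\rho]^d$ contains at least $\lfloor\ell\rho/2\rfloor$ translates of $Q$ at mutual distances at least one. The restrictions of $Z$ to these translates are independent by Lemma~\ref{lem:cov}. Lemma~\ref{lem:lower} with $x=z_k$ therefore gives
\[
P\Big(\sup_{[0,\ell]^d}V<e^{-\tau/2}z_k\Big)\le(1-c)^{\lfloor\ell\rho/2\rfloor}\le Ce^{-y/4}.
\]
Since $z_k\le2\sqrt k$, we have $e^{-\tau/2}z_k\ge z_k-y/(2\sqrt k)$.

Let $t^*$ be the lexicographically first maximizer of $V$ on $[0,\ell]^d$. By independence, $Z_\tau(t^*)$ is centered normal with variance $1-e^{-\tau}\le\tau$. Hence $P\{Z_\tau(t^*)<-y/(2\sqrt k)\}\le e^{-y/4}$. Because $S\ge V(t^*)+Z_\tau(t^*)$, we conclude that $P(S<z_k-y/\sqrt k)\le Ce^{-y/4}$.

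(ii) Take $\alpha=2H$, so that $k=d/H$ and $\sqrt2B^H$ has the law of $X$. Part (i), applied to $Z$, gives $EZ^*=z_k+O(k^{-1/2})$, where $Z^*=\sup_{[0,1]^d}Z$. By Lemma~\ref{lem:cov}, the increment variances of $X$ and $Z$ on $[0,1]^d$ have ratio between $e^{-2\alpha d}$ and $e^{2\alpha d}$. The Sudakov--Fernique inequality gives
\[
e^{-\alpha d}EZ^*\le E\sup_{[0,1]^d}X\le e^{\alpha d}EZ^* .
\]
Since $\alpha z_k=O(k^{-1/2})$, it follows that $E\sup_{[0,1]^d}X=z_k+O(k^{-1/2})$. Substituting \eqref{eq:zk} and dividing by $\sqrt2$ gives the stated expansion.
\end{proof}

\end{document}
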